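\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{$t^{1/3}$ Fluctuations of Directed Polymers and the KPZ Equation with Finite-Range Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext[1]{{\em Key words and phrases.} directed polymer, KPZ equation, fluctuation exponents, superdiffusivity.

{\em MSC}: 60K35, 60H15, 82D60.}

\begin{abstract}
We study a Brownian directed polymer on $\R$ in a Gaussian or Poisson potential which is white in time and has finite range in space. In the Gaussian case the free energy solves the KPZ equation with spatially smooth noise. The strength and the range of the noise are arbitrary and fixed, and no exact formula or explicit invariant measure is known. We prove that the free energy fluctuates by at most $t^{1/3+o(1)}$ and the path by at most $t^{2/3+o(1)}$. Under a unimodality condition on the potential we prove matching lower bounds. Thus the fluctuation exponents exist and equal $1/3$ and $2/3$, the roughness exponent is $1/2$, and the diffusivity is $t^{1/3+o(1)}$. The proof writes the variance through an antisymmetric interaction of two polymers, which cancels exactly between their first and last meetings.
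\end{abstract}

\section{Introduction}

A Brownian directed polymer is a Brownian path reweighted by a random space-time potential. Let $W$ be either a Gaussian white noise on $[0,\infty)\times\R$, or a Poisson point process there with constant intensity $\nu>0$. Let $\varrho\not\equiv0$ be a smooth even function supported in $[-\frac12,\frac12]$. The energy of a continuous path $X:[0,t]\to\R$ is
\begin{equation}
H(X)=\int_0^t\!\int_\R \varrho(X_s-y)\,W(ds,dy).
\end{equation}
Any bounded support can be reduced to this one by Brownian scaling. We assume nothing about the size of $\varrho$, so the temperature is arbitrary.

Given a reference law $\mu$ on paths, the free energy and the polymer measure are
\begin{equation}\label{def}
h=\log\int e^{H}d\mu,\qquad \la F\ra=e^{-h}\int F\,e^{H}d\mu .
\end{equation}
We write $P$, $E$ and $\|\cdot\|_q$ for the joint law of the noise and the path, so that $E[F(X)]=E\la F\ra$. The polymer is called {\it free} if $\mu$ is Brownian motion started at $0$, and {\it pinned} if $\mu$ is the Brownian bridge from $0$ to $0$. The free energy of the bridge from $x$ to $y$ is denoted by $g(x,y)$.

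When $W$ is Gaussian, the Feynman--Kac formula connects these objects to the Kardar--Parisi--Zhang equation
\begin{equation}\label{KPZ}
\partial_t \mathsf h=\tfrac12(\partial_x\mathsf h)^2+\tfrac12\partial_x^2\mathsf h+\varrho*\dot W .
\end{equation}
The free energy of the free polymer has the law of $\mathsf h(t,0)$ for flat initial data. Up to a constant, $g(0,x)-x^2/2t$ is the narrow wedge solution. The slope $u=\partial_x\mathsf h$ solves the stochastic Burgers equation. If an infinitesimal mass is added at the origin to the data $u(0,\cdot)=0$, the mean response $S(x,t)$ of $u(t,x)$ is the density under $P$ of the endpoint of the free polymer. This endpoint therefore plays the part of the second class particle in an exclusion process, and we define the diffusivity by
\begin{equation}
D(t)=t^{-1}\int x^2S(x,t)\,dx=t^{-1}E[X_t^2].
\end{equation}

It was predicted in \cite{FNS,HHF,KPZ} that $h$ fluctuates on the scale $t^\chi$ and $X$ on the scale $t^\xi$, where
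\begin{equation}\label{conj}
\chi=1/3,\qquad \xi=2/3,
\end{equation}
whatever the short range structure of the noise. In particular $D(t)$ should grow like $t^{1/3}$. The argument has two parts. Balancing the cost of a displacement against the available gain in free energy gives $\chi=2\xi-1$. This part is robust; see \cite{C} for a version in first passage percolation. The second relation, $2\chi=\xi$, says that the height profile has diffusive increments. For $\varrho=\delta$ one reads it off from the invariance of white noise. For smooth $\varrho$ stationary solutions exist \cite{DGR} (see also \cite{BL}), but no description of them is available. The problem is surveyed in \cite{BK}.

The existing proofs of (\ref{conj}) at fixed parameters use exact formulas, as in \cite{J,FS,ACQ}, or an explicit invariant measure. Quastel and Valk\'o \cite{QV} proved a Tauberian form of $D(t)\ge Ct^{1/3}$ for every finite-range exclusion process with drift, by comparing it with a solvable process which has the same Bernoulli invariant measures. Product invariant measures also underlie the proofs for the nearest neighbor exclusion process \cite{BS}, for (\ref{KPZ}) with $\varrho=\delta$ \cite{BQS}, for the log-gamma and O'Connell--Yor polymers \cite{S,SV}, and for a class of interacting diffusions \cite{LNS}. See \cite{DZ} for a recent discussion of how little is known beyond such examples. For the polymers (\ref{def}) and their close relatives, the best bounds on the exponents that we know of are, in various senses,
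\[
1/8\le\chi\le1/2,\qquad 3/5\le\xi\le3/4;
\]
see \cite{NP,P,M,CY,BTV,La}.

In this article we prove (\ref{conj}) for the polymers (\ref{def}). Set
\begin{equation}
\begin{array}{lll}
\Lambda=\sqrt{\log t}, & R=\varrho*\varrho & \mbox{(Gaussian case)},\\[4pt]
\Lambda=\log t/\log\log t, & R=\kappa*\kappa,\quad \kappa=e^\varrho-1 & \mbox{(Poisson case)}.
\end{array}
\end{equation}
In both cases $e^{C\Lambda}=t^{o(1)}$.

\begin{theorem}\label{thm_upper}
For every $q<\infty$ there is $C<\infty$ such that the free and the pinned polymer satisfy, for all large $t$,
\begin{equation}
\|h-Eh\|_q\le t^{1/3}e^{C\Lambda},\qquad
\Big\|\max_{s\le t}|X_s|\Big\|_q\le t^{2/3}e^{C\Lambda}.
\end{equation}
\end{theorem}

For the lower bounds we use the following unimodality condition.
\begin{itemize}
\item[(U)] In the Gaussian case, $R$ is nonincreasing on $[0,\infty)$. In the Poisson case, $|\kappa|$ is log-concave.
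\end{itemize}
The first holds whenever $\varrho$ is nonincreasing on $[0,\infty)$. The second holds, for example, when $\kappa$ is a multiple of the bump $\exp(-1/(1-4x^2))\one_{\{|x|<1/2\}}$.

\begin{theorem}\label{thm_lower}
Assume {\rm (U)}.

\noindent 1. There are $c>0$ and $C<\infty$ such that the free and the pinned polymer satisfy, for all large $t$,
\begin{equation}
\Var(h)\ge c\,t^{2/3}\Lambda^{-16/3},\qquad E\max_{s\le t}|X_s|\ge t^{2/3}e^{-C\Lambda}.
\end{equation}
2. For every $\epsilon>0$, both polymers satisfy
\begin{equation}\label{anti1}
\lim_{t\to\infty}\sup_{a\in\R}P(|h-a|\le t^{1/3-\epsilon})=0,
\end{equation}
and the free polymer satisfies
\begin{equation}\label{anti2}
\lim_{t\to\infty}\sup_{a\in\R}P(|X_t-a|\le t^{2/3-\epsilon})=0.
\end{equation}
\end{theorem}

The two theorems immediately give the exponents.

\begin{cor}
Assume {\rm (U)}. For the free polymer, $\Var(h)=t^{2/3+o(1)}$ and $D(t)=t^{1/3+o(1)}$, and
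\begin{equation}
\frac{\log|h-Eh|}{\log t}\to\frac13,\qquad \frac{\log|X_t|}{\log t}\to\frac23
\end{equation}
in probability. The statements about $h$ also hold for the pinned polymer.
\end{cor}

We also obtain the diffusive size of the height increments below the scale $t^{2/3}$.

\begin{theorem}\label{thm_rough}
Assume {\rm (U)} and let $\epsilon>0$. There are $c>0$ and $C<\infty$ such that for all large $t$ and all $2\le r\le t^{2/3-\epsilon}$,
\begin{equation}
c\,r\Lambda^{-4}\le \Var\big(g(0,r)-g(0,0)\big)\le r\,e^{C\Lambda}.
\end{equation}
\end{theorem}

The idea is easiest to state in the Gaussian case. Let $Y$ be a second polymer in the same environment, whose reference law is translated by $y$. An integration by parts in the noise gives
\begin{equation}\label{idea}
\Var(h)=\int_0^\infty E\Big\la\int_0^tR'(X_s-Y_s)\,ds\Big\ra\,dy .
\end{equation}
The two polymers may travel together for a time of order $t$. However, $R'$ is odd, and the polymers can be exchanged between their first and last meetings. So that whole stretch contributes exactly zero. What remains is the time during which they are close but have not yet met, or will not meet again, and this is $t^{o(1)}$. Hence $\Var(h)$ is at most $t^{o(1)}$ times the range of $y$ for which the polymers come close. This is the missing inequality $2\chi\le\xi$. Under (U) the remaining contribution has a definite sign, which leads to the lower bounds.

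\medskip
{\it Remarks.} 1. The closest earlier work in method is that of Gu and Quastel \cite{GQ}, who use Gaussian integration by parts in the noise to give a direct proof that white noise is invariant when $\varrho=\delta$. Integration by parts in Brownian initial data is used in \cite{Pi,GK}. The exchange of paths at a meeting time goes back to Karlin and McGregor \cite{KM}. Lemma \ref{lem_wander} is a form of the known inequality $2\xi-1\le\chi$; compare \cite{NP,M,CY}.

2. We do not remove the factors $t^{o(1)}$, and we do not identify a limit law. Our $D(t)$ refers to flat initial data and not to a stationary solution. The proof uses continuous translations, so it does not cover polymers on the lattice.

3. Throughout, $t$ is large. The constants $c,C$ change from line to line and depend only on $\varrho$, $\nu$ and the parameters $p,q,N,\epsilon$ of the statement at hand.

\section{Integration by parts}

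Call a polymer {\it admissible} if its reference law is a Brownian motion from some $x$ with drift $\theta$, $|\theta|\le1$, or a Brownian bridge from $x$ to $y$ with $|y-x|\le t$. When two polymers $X,Y$ appear inside $\la\cdot\ra$, they are independent given $W$. For an event $B$ we write $\la B\ra$ for $\la\one_B\ra$.

We begin with some elementary facts. If $\psi$ is a deterministic continuous path, then the shear $(s,y)\mapsto(s,y-\psi_s)$ preserves the law of $W$. So does the reflection $y\mapsto-y$. Therefore, as random functions of the path,
\begin{equation}\label{shear}
H(\cdot+\psi)\stackrel{d}{=}H(\cdot)\stackrel{d}{=}H(-\,\cdot).
\end{equation}
If $f$ is supported on a set of area at most $2m$, then
\begin{equation}\label{expmom}
E\exp\int f\,dW\le e^{Cm},
\end{equation}
where $C$ depends on $\|f\|_\infty$. By Jensen's inequality $e^{-h}\le\int e^{-H}d\mu$. It follows that $e^{h}$ and $e^{-h}$ have all moments, and that
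\begin{equation}\label{crude}
P(X\in B)\le e^{Ct}\mu(B).
\end{equation}
It also follows that free energies are smooth $L^p(P)$-valued functions of the endpoints, for every $p<\infty$, and can be differentiated under the integral sign. We work with their smooth versions. In particular, when the reference law of a polymer $Y$ is translated, its free energy changes at the rate
\begin{equation}
U=\la H'(Y)\ra,\qquad H'(Y)=\int_0^t\!\int\varrho'(Y_s-y)\,W(ds,dy).
\end{equation}
We call $U$ the {\it force} on $Y$.

For an interval $I\subset[0,t]$ of length $m$, let $g_I(z,w)$ be the free energy of the bridge from $z$ to $w$ over $I$, computed with the noise in $I\times\R$. By (\ref{shear}), its law does not depend on $z,w$. Put
\[
Z_I(z,w)=(2\pi m)^{-1/2}\exp\{-(w-z)^2/2m+g_I(z,w)\}.
\]
The energy is additive over time intervals. So, conditionally on the path outside the interior of $I$, a polymer is distributed on $I$ as the bridge polymer between its two endpoints. Here and below we use versions of the energies which are jointly measurable in the path and the noise. By Fubini's theorem, an identity which holds almost surely for each path then holds almost surely for almost every path.

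For two paths let $d=Y-X$, and let $\tau$ and $\tau'$ be the first and last zeros of $d$ in $[0,t]$. If there is no zero, set $\tau=\infty$ and $\tau'=-\infty$, so that $[\tau,\tau']$ is empty.

\begin{lemma}\label{lem_switch}
1. For admissible $X,Y$, the measure $\la\cdot\ra$ is invariant under exchanging $X$ and $Y$ on $[\tau,\tau']$.

\noindent 2. Let $z<z'$ and $w<w'$. Given $W$, the bridge polymers over $I$ from $z$ to $w$ and from $z'$ to $w'$ meet with probability
\begin{equation}\label{KMcG}
\frac{Z_I(z,w')Z_I(z',w)}{Z_I(z,w)Z_I(z',w')}.
\end{equation}
In particular this ratio is at most $1$.
\end{lemma}

\begin{proof}
Exchanging the paths on a time interval does not change $H(X)+H(Y)$, so it is enough to consider the reference laws. By conditioning on the endpoints we can assume that both are bridges. Then $X+Y$ and $d$ are independent, and an exchange changes the sign of $d$.

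Let $n_{a,b}$ be the law of the bridge $d$ from $a$ to $b$, multiplied by the transition density and restricted to paths with a zero. By the reflection principle, a change of sign after $\tau$ maps $n_{a,b}$ to $n_{a,-b}$. By time reversal, a change of sign before $\tau'$ maps $n_{a,-b}$ to $n_{-a,-b}$. A global change of sign maps this back to $n_{a,b}$. The composition changes the sign exactly on $[\tau,\tau']$, which proves part 1.

The first of the three maps takes the pairs $z\to w$, $z'\to w'$ which meet onto all pairs $z\to w'$, $z'\to w$. It preserves their weights, which proves part 2.
\end{proof}

For a smooth function $\varphi$, let $\varphi^+(v)$ and $\varphi^-(v)$ be the maximum and the minimum of $|\varphi'|$ on $[v-\|\varrho\|_\infty,v+\|\varrho\|_\infty]$.

\begin{prop}\label{prop_ibp}
Let $X,Y$ be admissible, let $h$ be the free energy of $X$ and let $U$ be the force on $Y$. Let $\varphi$ be smooth, with $\varphi'$ of polynomial growth. Then
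\begin{equation}\label{ibp}
-E[\varphi(h)U]=E\Big\la\int_{[0,t]\setminus[\tau,\tau']}k_s(X_s,Y_s)\,ds\Big\ra,
\end{equation}
where the kernel $k$ is a function of $W$ which satisfies
\begin{equation}\label{kup}
k_s(z,z')=-k_s(z',z),\qquad |k_s(z,z')|\le C\varphi^+(h)\one_{\{|z-z'|\le1\}} .
\end{equation}
If {\rm (U)} holds and $\varphi$ is nondecreasing, then also
\begin{equation}\label{klow}
k_s(z,z')\ge c\,\varphi^-(h)\,|R'(z-z')|\qquad\mbox{for } z<z'.
\end{equation}
\end{prop}

\begin{proof}
By antisymmetry and Lemma \ref{lem_switch}, the integral of $k_s(X_s,Y_s)$ over $[\tau,\tau']$ has mean zero under $\la\cdot\ra$. So it suffices to prove (\ref{ibp}) with the integral over all of $[0,t]$.

{\it Gaussian case.} For fixed paths $X,Y$ the covariance of $H'(Y)$ and $H(X)$ is
\[
\Gamma(Y,X)=\int_0^tR'(Y_s-X_s)\,ds=-\Gamma(X,Y).
\]
Let $\tilde\mu$ and $\tilde h$ be the reference law and the free energy of $Y$. Then
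\[
E[\varphi(h)U]=\int E\big[H'(Y)\,\varphi(h)\,e^{H(Y)}e^{-\tilde h}\big]\,\tilde\mu(dY).
\]
We apply Gaussian integration by parts to $H'(Y)$. The other three factors give
\[
E[\varphi(h)U]=E\big[\varphi'(h)\la\Gamma(Y,X)\ra\big]
+E\big[\varphi(h)\la\Gamma(Y,Y)-\Gamma(Y,\tilde Y)\ra\big],
\]
where $\tilde Y$ is another copy of the polymer $Y$. The last expectation vanishes because $\Gamma$ is antisymmetric. So we can take $k_s(z,z')=\varphi'(h)R'(z-z')$, and (\ref{kup}) and (\ref{klow}) are clear.

{\it Poisson case.} Now $U$ is the sum of $\la\varrho'(Y_s-y)\ra$ over the points $(s,y)$ of $W$ with $s\le t$. For fixed $s$ put
\[
\alpha(y)=\la\kappa(X_s-y)\ra,\qquad \beta(y)=\la\kappa(Y_s-y)\ra .
\]
If a point is added at $(s,y)$, then $h$ becomes $h+\log(1+\alpha(y))$, and the new point contributes $-\beta'(y)/(1+\beta(y))$ to $U$. The Mecke formula \cite{LP} states that $E\sum_{x\in W}f(x,W)=\nu\int Ef(x,W+\delta_x)\,dx$. It gives
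\[
-E[\varphi(h)U]=\nu E\int_0^t\!\int\varphi\big(h+\log(1+\alpha)\big)\frac{\beta'}{1+\beta}\,dy\,ds .
\]
The inner integral is the integral of a one-form along the curve $y\mapsto(\alpha,\beta)$. This curve has finite length, starts and ends at the origin, and lies in a compact subset of the convex region $\{\alpha,\beta>-1\}$. The exterior derivative of the form is $G\,d\alpha\wedge d\beta$, where
\[
G(\alpha,\beta)=\frac{\varphi'(h+\log(1+\alpha))}{(1+\alpha)(1+\beta)}.
\]
Let $f(\alpha,\beta)=\int_0^1\lambda\, G(\lambda\alpha,\lambda\beta)\,d\lambda$. Then $2f+\alpha f_\alpha+\beta f_\beta=G$, so the form $f\,(\alpha\,d\beta-\beta\,d\alpha)$ has the same exterior derivative. It therefore has the same integral along the curve. This proves the identity with
\[
k_s(z,z')=\nu\int f(\alpha(y),\beta(y))\big[\kappa'(z-y)\kappa(z'-y)-\kappa(z-y)\kappa'(z'-y)\big]dy .
\]
Both $1+\lambda\alpha$ and $1+\lambda\beta$ lie between $e^{-\|\varrho\|_\infty}$ and $e^{\|\varrho\|_\infty}$. Hence $|f|\le C\varphi^+(h)$, which gives (\ref{kup}). If $\varphi$ is nondecreasing then $f\ge c\varphi^-(h)$. Under (U) the expression in square brackets is nonnegative for $z<z'$, and its integral over $y$ is $2R'(z-z')$. This gives (\ref{klow}).
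\end{proof}

\section{Near collisions}

To estimate the right hand side of (\ref{ibp}) we use two local bounds. They follow from standard concentration inequalities, and we prove them in Section \ref{sec_local}.

\begin{lemma}\label{lem_kernel}
For every $N$ there is $K$ such that for every interval $I\subset[0,t]$ of length $m>0$,
\begin{equation}\label{kernel}
\max_{|z|,|w|\le t^2}|g_I(z,w)-Eg_I(z,w)|\le K\Lambda(1\vee m)^{1/2}
\end{equation}
outside an event of probability $t^{-N}(1\wedge m)^2$.
\end{lemma}

\begin{lemma}\label{lem_holder}
For every $N$ there is $K$ such that every admissible polymer satisfies
\begin{equation}\label{holder}
|X_s-X_{s'}|\le K\Lambda|s-s'|^{1/4}\qquad\mbox{whenever } |s-s'|\le1,
\end{equation}
outside an event of probability $t^{-N}$.
\end{lemma}

Let $T$ be the Lebesgue measure of the set of $s\in[0,t]\setminus[\tau,\tau']$ with $|d_s|\le1$, and let $\mathcal C$ be the event $\{\min_s|d_s|\le1\}$. By Proposition \ref{prop_ibp},
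\begin{equation}\label{ibpT}
|E[\varphi(h)U]|\le CE\big[\varphi^+(h)\la T\ra\big].
\end{equation}

\begin{prop}\label{prop_near}
For every $p\ge1$ there is $C$ such that any two admissible polymers satisfy
\begin{equation}
\|\la T\ra\|_p\le e^{C\Lambda}P(\mathcal C)^{1/2p}.
\end{equation}
\end{prop}

\begin{proof}
We can assume $X_0=0$. Take $N=3p$, and let $K$ be large enough for both lemmas. Fix $0<s<t-1$ and let $I=[s,s+1]$. Let $B_s$ be the event that
\[
\tau>s,\qquad |d_s|\le1,\qquad |d_{s+1}|\le1+2K\Lambda,
\]
and that both paths are in $[-t^2,t^2]$ at times $s$ and $s+1$. It depends only on the paths outside the interior of $I$. Condition on these, and suppose that $B_s$ and (\ref{kernel}) hold. If $d_sd_{s+1}\le0$, the paths meet during $I$. Otherwise, by (\ref{KMcG}), they meet during $I$ with probability at least
\[
\exp\{-d_sd_{s+1}-4K\Lambda\}\ge e^{-C\Lambda}.
\]
Thus $\la B_s\ra\le e^{C\Lambda}\la s<\tau\le s+1\ra$ whenever (\ref{kernel}) holds.

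If both paths satisfy (\ref{holder}), then $\tau>s$ and $|d_s|\le1$ imply $B_s$. We conclude that
\[
\la\tau>s,\ |d_s|\le1\ra\le e^{C\Lambda}\la s<\tau\le s+1\ra+\mathcal E_s,
\]
where $0\le\mathcal E_s\le1$ and $E\mathcal E_s\le3t^{-N}$. Now integrate over $s$. The first term on the right gives at most $e^{C\Lambda}\la\tau\le t\ra\le e^{C\Lambda}\la\mathcal C\ra$. The remaining times $s\in[t-1,t]$ contribute at most $\la\mathcal C\ra$.

The times after $\tau'$ are treated in the same way, with $I=[s-1,s]$. Altogether
\[
\la T\ra\le e^{C\Lambda}\la\mathcal C\ra+\mathcal E,\qquad \|\mathcal E\|_p\le 2t\,(3t^{-N})^{1/p}\le t^{-1}.
\]
We also have $\la T\ra\le t\la\mathcal C\ra$, so $\mathcal E$ can be replaced by $(t\mathcal E\la\mathcal C\ra)^{1/2}$. The proposition follows from the Schwarz inequality and $\|\la\mathcal C\ra\|_p\le P(\mathcal C)^{1/p}$.
\end{proof}

In the other direction, two polymers cannot separate without spending some time at a distance where $R'\ne0$. For each bounded interval $J\subset\R$ fix a smooth function $\varphi_J$ with
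\begin{equation}\label{phiJ}
0\le\varphi_J'\le1,\qquad \varphi_J^-=1\ \mbox{ on } J,\qquad \|\varphi_J\|_\infty\le C(1+|J|).
\end{equation}

\begin{prop}\label{prop_sep}
Assume {\rm (U)}, and put $L=-E[\varphi_J(h)U]$.

\noindent 1. Let $X$ be the pinned polymer and $Y$ the bridge polymer from $0$ to $b\in(0,t]$. Then $L\ge0$, and if $b\ge1$,
\begin{equation}
P(h\in J)\le C\Lambda^4L+t^{-1}.
\end{equation}
2. Let $X$ be the free polymer, and let $Y$ start from $0$ with drift $\theta\in(0,1]$. Then $Q=\la\sgn d_t\ra$ lies in $[0,1]$, and
\begin{equation}
E[Q\one_{\{h\in J\}}]\le C\Lambda^4L+\theta+t^{-1}.
\end{equation}
\end{prop}

\begin{proof}
In both cases $\tau=0$, so $L=E\la V\ra$ with $V=\int_{\tau'}^tk_s(X_s,Y_s)\,ds$. By (\ref{klow}), $V\ge0$ when $d_t>0$. Since $R(0)>0=R(1)$, there is an interval $[a_1,a_2]\subset(0,1)$ on which $|R'|\ge c$. If $d_t\ge1$, then $d$ crosses this interval after $\tau'$. Let $\mathcal H$ be the event that both paths satisfy (\ref{holder}) with $N=2$. On $\mathcal H$ the crossing takes time at least $c\Lambda^{-4}$. So
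\begin{equation}\label{Vlow}
V\ge c\Lambda^{-4}\one_{\{h\in J\}}\qquad\mbox{on } \mathcal H\cap\{d_t\ge1\}.
\end{equation}
This proves part 1, where $d_t=b$.

In part 2 the pair has density proportional to $e^{H(X)+H(Y)+\theta Y_t}$ with respect to two independent Brownian motions from $0$. Exchanging the two whole paths multiplies this density by $e^{-\theta d_t}$, and changes the signs of $V$ and $d_t$. Hence
\[
\la V\ra=\la V(1-e^{-\theta d_t})_+\ra,\qquad Q=\la(1-e^{-\theta d_t})_+\ra .
\]
The event $\{d_t<1\}$ contributes at most $\theta$ to $Q$. So (\ref{Vlow}) gives
\[
\la V\ra\ge c\Lambda^{-4}\one_{\{h\in J\}}\big(Q-\theta-\la\mathcal H^c\ra\big),
\]
and we take expectations.
\end{proof}

\section{Upper bounds}

In this section $X$ is the free or the pinned polymer. Put
\[
M=\max_{s\le t}|X_s|,\qquad \sigma_q=1+\|h-Eh\|_q .
\]

\begin{lemma}\label{lem_wander}
For $q\ge2$ and $r>0$,
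\begin{equation}
P(M\ge r)\le C(\sigma_qt/r^2)^q .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta=X_{s+m}-X_s$. Under $\mu$ it is a centered Gaussian variable with variance $v\le m$. Tilting $\mu$ by $e^{\theta\Delta}$ shifts the path by a deterministic continuous function. Therefore, by (\ref{shear}),
\[
\la e^{\theta\Delta}\ra=\exp\{\theta^2v/2+\hat h-h\},
\]
where $\hat h$ has the same law as $h$. With $\theta=r/m$ this gives $\la\Delta\ge r\ra\le\exp\{-r^2/2m+\hat h-h\}$. The same holds for $-\Delta$. Splitting according to whether $\hat h-h$ exceeds $r^2/4m$, we get
\[
P(|\Delta|\ge r)\le2e^{-r^2/4m}+2(8\sigma_qm/r^2)^q\le C(\sigma_qm/r^2)^q .
\]
If $M\ge r$, then for some $j\ge0$ one of the $2^j$ increments over the dyadic intervals of length $2^{-j}t$ has size at least $c\,2^{-j/8}r$. Hence
\[
P(M\ge r)\le C(\sigma_qt/r^2)^q\sum_{j\ge0}2^{j(1-3q/4)},
\]
and the sum is finite.
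\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_upper}]
It is enough to consider even integers $q\ge2$. Translate the reference law by $y$, and let $Y$, $h(y)$ and $U_y=h'(y)$ be the resulting polymer, free energy and force. Take $\varphi(v)=(v-Eh)^{q-1}$. Spatial translations of $W$ are mixing, so $E[\varphi(h)(h(r)-Eh)]\to0$ as $r\to\infty$. Therefore
\[
E(h-Eh)^q=\lim_{r\to\infty}E[\varphi(h)(h-h(r))]=-\lim_{r\to\infty}\int_0^rE[\varphi(h)U_y]\,dy .
\]
Since $\varphi^+(h)\le C(1+|h-Eh|)^{q-2}$, (\ref{ibpT}) and H\"older's inequality give
\[
|E[\varphi(h)U_y]|\le C\sigma_q^{q-2}\|\la T\ra\|_{q/2}.
\]
On $\mathcal C$ one of the polymers moves a distance $(y-1)/2$ from its starting point, so $P(\mathcal C)\le2P(M\ge(y-1)/2)$. Applying Proposition \ref{prop_near} with $p=q/2$ and dividing by $\sigma_q^{q-2}$, we obtain
\begin{equation}\label{main}
\sigma_q^2\le e^{C\Lambda}\Big(1+\int_0^\infty P(M\ge r)^{1/q}\,dr\Big).
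\end{equation}
By Lemma \ref{lem_wander} the integral is at most $C(\sigma_qt)^{1/2}$. Thus $\sigma_q^{3/2}\le e^{C\Lambda}t^{1/2}$, which is the first bound. The second follows, because Lemma \ref{lem_wander} gives $\|M\|_q\le C(\sigma_qt)^{1/2}$.
\end{proof}

\section{Monotonicity and lower bounds}

In this section we assume (U) and write $\sigma=\sigma_2$ and $Z=Z_{[0,t]}$. We bound the quantity $L$ of Proposition \ref{prop_sep} from above, using the monotonicity contained in Lemma \ref{lem_switch}.

\begin{lemma}\label{lem_mono}
Let $\varphi$ be smooth, with $\varphi$ and $\varphi'$ bounded.

\noindent 1. Let $h=g(0,0)$ and let $U_b$ be the force on the bridge polymer from $0$ to $b$. For $r>0$,
\begin{equation}\label{mono1}
\Big|\int_0^rE[\varphi(h)U_b]\,db+E\big[\varphi(h)(h-g(0,r))\big]\Big|\le\|\varphi\|_\infty\,r^2/t .
\end{equation}
2. Let $h$ be the free energy of the free polymer and let $U^\theta$ be the force on the polymer from $0$ with drift $\theta\ge0$. Then
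\begin{equation}\label{mono2}
|E[\varphi(h)U^\theta]|\le2\theta\|\varphi\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
1. We have $U_b=\partial_xg(0,b)+\partial_yg(0,b)$, and the second term integrates to $g(0,r)-h$. Since (\ref{KMcG}) is at most $1$, $\partial_x\log Z(x,y)$ is nondecreasing in $y$. That is,
\[
\zeta=\partial_xg(0,b)-\partial_xg(0,0)+b/t\ge0 .
\]
The law of $g(x,y)$ does not depend on $x$. Differentiating the means of $g$ and of $\Phi(g)$, where $\Phi'=\varphi$, we find that $E\zeta=b/t$ and $E[\varphi(h)\partial_xg(0,0)]=0$. Hence
\[
|E[\varphi(h)\partial_xg(0,b)]|=|E[\varphi(h)(\zeta-b/t)]|\le2\|\varphi\|_\infty b/t,
\]
and we integrate over $b$.

2. Let $h_\theta(x)$ be the free energy for Brownian motion from $x$ with drift $\theta$. Then
\[
\exp\{h_\theta(x)+\theta x-h_0(x)\}=e^{-\theta^2t/2}\,\frac{\int Z(x,y)e^{\theta y}dy}{\int Z(x,y)\,dy}.
\]
For $x<x'$ the ratio $Z(x',y)/Z(x,y)$ is nondecreasing in $y$, so the right hand side is nondecreasing in $x$. Thus $\zeta=U^\theta-U^0+\theta\ge0$. By translation invariance $E\zeta=\theta$ and $E[\varphi(h)U^0]=0$, and we conclude as before.
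\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lower}]
{\it The free energy of the pinned polymer.} Integrate part 1 of Proposition \ref{prop_sep} over $b\in[0,r]$, where $2\le r\le t$. By (\ref{mono1}) and (\ref{phiJ}),
\[
(r-1)\big(P(h\in J)-t^{-1}\big)\le C\Lambda^4(1+|J|)(\sigma+r^2/t).
\]
Theorem \ref{thm_upper} allows the choice $r=(\sigma t)^{1/2}$, which gives
\begin{equation}\label{dens1}
P(h\in J)\le C\Lambda^4(1+|J|)(\sigma/t)^{1/2}+t^{-1}.
\end{equation}
Since $\sigma\le t^{1/3+o(1)}$, this proves (\ref{anti1}). For $J=[Eh-2\sigma,Eh+2\sigma]$ the left hand side is at least $3/4$. Hence
\begin{equation}\label{siglow}
\sigma^{3/2}\ge c\,t^{1/2}\Lambda^{-4},
\end{equation}
which is the lower bound on the variance.

{\it The free energy of the free polymer.} Part 2 of Proposition \ref{prop_sep} and (\ref{mono2}) give, for $0<\theta\le1$,
\begin{equation}\label{dens2}
E[Q\one_{\{h\in J\}}]\le C\Lambda^4\theta(1+|J|)+t^{-1}.
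\end{equation}
By (\ref{shear}), $Y_t$ has the law of $X_t+\theta t$ under $P$. So
\[
E[1-Q]=2P(Y_t<X_t)\le2P(|X_t|\ge\theta t/2),
\]
and therefore
\[
P(h\in J)\le2P(|X_t|\ge\theta t/2)+C\Lambda^4\theta(1+|J|)+t^{-1}.
\]
Taking $\theta=t^{-1/3+\epsilon/2}$ with $\epsilon$ small, and using Theorem \ref{thm_upper}, we get (\ref{anti1}). Next take $\theta=C_1(\sigma/t)^{1/2}$. By Lemma \ref{lem_wander} the first term on the right is at most $1/4$ if $C_1$ is large. With $J=[Eh-2\sigma,Eh+2\sigma]$ we get (\ref{siglow}) again.

{\it The path.} For either polymer, (\ref{main}) with $q=2$ and Markov's inequality give $\sigma^2\le e^{C\Lambda}(1+2\|M\|_4)$. So $\|M\|_4\ge t^{2/3}e^{-C\Lambda}$ by (\ref{siglow}). Since $\|M\|_4\le\|M\|_1^{1/7}\|M\|_8^{6/7}$, Theorem \ref{thm_upper} gives the lower bound on $EM$.

It remains to prove (\ref{anti2}). Take $\theta=2t^{-1/3-\epsilon}$, and let $J$ be centered at $Eh$ with length $t^{1/3+\epsilon/2}$. Then $P(h\in J)\to1$, so (\ref{dens2}) shows that $EQ\to0$. Let $F_X$ and $F_Y$ be the distribution functions of $X_t$ and $Y_t$ under $\la\cdot\ra$. They are continuous, and $F_Y\le F_X$ because the second law is the first one tilted by $e^{\theta y}$. For any $a$,
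\[
Q=2\int(F_X-F_Y)\,dF_X\ge2\int_{-\infty}^a(F_X-F_Y(a))_+\,dF_X=(F_X(a)-F_Y(a))^2 .
\]
Hence $P(a-\theta t<X_t\le a)=E[F_X(a)-F_Y(a)]\le(EQ)^{1/2}$, uniformly in $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rough}]
Let $h=g(0,0)$ and $h_r=g(0,r)$. Take $\varphi=\varphi_J$, where $J$ is centered at $Eh$ with length $t^{1/3+\epsilon/2}$. A shear followed by a reflection shows that $(h,h_r)$ has the law of $(h_r,h)$. So
\[
E[\varphi(h)(h-h_r)]=\tfrac12E\big[(\varphi(h)-\varphi(h_r))(h-h_r)\big]=\tfrac12\Var(h-h_r)+O(t^{-1}).
\]
In the last step we used that $\varphi'=1$ on $J$, and that by Theorem \ref{thm_upper} $P(h\notin J)$ is smaller than any power of $t$. By Proposition \ref{prop_sep}, (\ref{ibpT}) and Proposition \ref{prop_near},
\[
c(r-1)\Lambda^{-4}\le-\int_0^rE[\varphi(h)U_b]\,db\le re^{C\Lambda}.
\]
The right hand side of (\ref{mono1}) is at most $Crt^{-\epsilon/2}$, and the theorem follows.
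\end{proof}

\section{Local estimates}\label{sec_local}

Here we prove Lemmas \ref{lem_kernel} and \ref{lem_holder}. Of the earlier material we use only the elementary facts stated before Lemma \ref{lem_switch}.

\begin{proof}[Proof of Lemma \ref{lem_kernel}]
Let $F=g_I(z,w)-Eg_I(z,w)$. We first check that for real $\lambda$,
\begin{equation}\label{conc}
\log Ee^{\lambda F}\le
\begin{cases}
Cm\lambda^2 & \mbox{(Gaussian case)},\\
Cm\lambda^2e^{C|\lambda|} & \mbox{(Poisson case)}.
\end{cases}
\end{equation}
In the Gaussian case the derivative of $F$ with respect to $W(s,y)$ is $\la\varrho(X_s-y)\ra$. Its squared norm in $L^2(I\times\R)$ is at most $R(0)m$, so (\ref{conc}) is the Gaussian concentration inequality.

In the Poisson case, adding a point at $(s,y)$ changes $F$ by $\mathcal DF=\log(1+\la\kappa(X_s-y)\ra)$. Thus $|\mathcal DF|\le C$ and $\int\!\!\int(\mathcal DF)^2\,dy\,ds\le Cm$. Wu's modified logarithmic Sobolev inequality \cite{W} states that
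\[
\operatorname{Ent}(e^{\lambda F})\le\nu E\Big[e^{\lambda F}\int\!\!\int\Psi(\lambda\mathcal DF)\,dy\,ds\Big],\qquad \Psi(x)=xe^x-e^x+1 .
\]
Since $\Psi(x)\le x^2e^{|x|}$, the derivative of $\lambda^{-1}\log Ee^{\lambda F}$ is at most $Cme^{C|\lambda|}$. Integrating from $0$ gives (\ref{conc}).

Now choose
\[
\lambda=c_0\,(1\vee m)^{-1/2}\Big(\frac{\log t}{\Lambda}+\log\frac1{1\wedge m}\Big).
\]
If $c_0$ is small, then (\ref{conc}) gives $Ee^{\pm2\lambda F}\le t^C$ in both cases.

Each partial derivative of $F$ in $(z,w)$ has the form $\la G\ra$, where $G=\int\!\!\int a_s\varrho'(X_s-y)\,W(ds,dy)$ and $0\le a_s\le1$ is deterministic. By Jensen's inequality and (\ref{expmom}), as in (\ref{crude}),
\[
Ee^{\pm\la G\ra}\le E\la e^{\pm G}\ra\le e^{Cm}.
\]
Hence $\|\nabla F\|_8\le Ct$. On a unit square we have the Sobolev inequality $\max f^4\le C\int(f^4+|\nabla f|^4)$. Apply it to $f=e^{\pm\lambda F/4}$ on $Ct^4$ squares, and use the Schwarz inequality. This gives
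\[
E\max_{|z|,|w|\le t^2}e^{\lambda|F|}\le t^C(1+\lambda^4)\le\Big(\frac t{1\wedge m}\Big)^{C'}.
\]
Since $\lambda K\Lambda(1\vee m)^{1/2}\ge c_0K\log(t/(1\wedge m))$, the lemma follows from Markov's inequality when $K$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_holder}]
We can assume $X_0=0$. By (\ref{crude}) there is $C_1$ such that $\max_s|X_s|\le C_1t$ outside an event of probability $e^{-t}$.

Consider the dyadic subintervals of $[0,t]$. There are $t/m$ of them of each length $m=2^{-j}t$. By Lemma \ref{lem_kernel} with $N+2$ in place of $N$, there is $K_0$ such that (\ref{kernel}) holds with $K=K_0$ for all of them, outside an event of probability $Ct^{-N-1}$. Fix an environment in which this is so.

For a dyadic interval $I$ of length $m$, let $\delta_I$ be the value of $X$ at the midpoint minus the average of its values $z,z'$ at the endpoints. Given $z,z'$, the value $w$ at the midpoint has a Gaussian law with mean $(z+z')/2$ and variance $m/4$, reweighted by $\exp\{g_{I_1}(z,w)+g_{I_2}(w,z')\}$, where $I_1,I_2$ are the two halves of $I$. If $|z|,|z'|\le C_1t$, the Gaussian law gives mass at least $1/2$ to $[-t^2,t^2]$. Therefore
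\[
\big\la|\delta_I|>b,\ \max_s|X_s|\le C_1t\big\ra\le4\exp\{4K_0\Lambda(1\vee m)^{1/2}-2b^2/m\}.
\]
Take $b=b_m=K_1\Lambda(m^{3/4}\vee m^{1/4})$. For large $K_1$ the right hand side is at most
\[
4\exp\{-K_1^2\Lambda^2(m\vee m^{-1})^{1/2}\}.
\]
Since $\Lambda^2\ge\log t$, the sum over all dyadic intervals is at most $t^{-N-1}$ if $K_1$ is large.

We have shown that, outside an event of probability $t^{-N}$, $|X_t|\le C_1t$ and $|\delta_I|\le b_{|I|}$ for every dyadic $I$. Now
\[
X_s=\frac st X_t+\sum_I\delta_I\,e_I(s),
\]
where $e_I$ is the tent function of height $1$ on $I$. The terms with $|I|=m$ add up to a function which is bounded by $b_m$ and has Lipschitz constant at most $2b_m/m$. So for $\eta=|s-s'|\le1$,
\[
|X_s-X_{s'}|\le C_1\eta+2\sum_mb_m\Big(1\wedge\frac\eta m\Big)\le C\Lambda\eta^{1/4}.\qedhere
\]
\end{proof}

\end{document}
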